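\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{propos}[subsection]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\G}{\mathbf G}
\newcommand{\D}{\mathcal D}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Unbounded denominators for Picard modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Picard modular form, in any dimension, is a congruence form if its
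Fourier--Jacobi series has bounded denominators at a Zariski dense set of torsion points.
We also show that a noncongruence Picard modular surface contains only finitely many
congruence modular curves.
\end{abstract}

\maketitle

\section{Introduction}

Let $\G$ be a linear algebraic $\Q$-group. A subgroup of $\G(\Q)$ is {\em arithmetic} if it is
commensurable with $\G(\Z)$. It is a {\em congruence} subgroup if, in addition, it contains the
kernel of reduction modulo some positive integer. A {\em congruence form} is a modular form for
such a subgroup. A power series over $\C$ has {\em bounded denominators} if its coefficients
generate a finitely generated additive group. For a series over a number field, this means that
some nonzero multiple has integral coefficients.

Congruence forms on $\SL_2$ have bounded denominators~\cite[Thm.~3.52]{Sh71}. The converse is the
unbounded denominators conjecture, which goes back to Atkin and Swinnerton-Dyer~\cite{ASD}. It was
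proved by Calegari, Dimitrov, and Tang~\cite[Thm.~1.0.1]{CDT}.

\begin{thma}[Unbounded denominators]
A holomorphic modular form for an arithmetic subgroup of $\SL_2(\Q)$ whose Fourier coefficients
lie in $\Z$ is a congruence form.
\end{thma}

The closing section of~\cite{CDT} raises the problem of extending Theorem~A to other groups; the
examples proposed there are $\SL_2(\mathbb F_q[t])$ and the mapping class groups. We solve this
problem for arithmetic groups which act, with cusps, on a Hermitian symmetric domain.

In higher rank there is nothing to prove. The reason is the following result of
Raghunathan~\cite{Ra} and Prasad and Raghunathan~\cite{PRag}; see the survey~\cite{PR08}.

\begin{thmb}[Congruence subgroup property]
Let $\G$ be an absolutely almost simple, simply connected, isotropic group over a number field
$F$. Let $S$ be a finite set of places which contains the Archimedean ones, and assume
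$\sum_{v\in S}{\rm rank}_{F_v}\G\geq2$. Assume also that $S$ contains a finite place, or a real
place $v$ where $\G(F_v)$ is not simply connected. Then every $S$-arithmetic subgroup of $\G(F)$
is an $S$-congruence subgroup.
\end{thmb}

Among the simply connected, almost $\Q$-simple, $\Q$-isotropic groups of Hermitian type, the only
ones not covered by Theorems~A and~B are the groups $\SU(n,1)$, $n\geq2$, over imaginary quadratic
fields. These groups do have noncongruence subgroups, since they have arithmetic subgroups with
infinite abelianization~\cite{Sh79,Wa}.

\subsection*{Picard modular forms and their denominators}
Let $K=\Q(\delta)$, where $\delta=i\sqrt d$ and $d$ is a positive integer, and let $n\geq 2$. After
multiplication by a scalar, any Hermitian space of signature $(n,1)$ over $K$ becomes
$V=K\oplus K^{n-1}\oplus K$ with the skew-Hermitian form
\[
\langle x,y\rangle=x_1\bar y_3-x_3\bar y_1-2\delta(x_2,y_2),\qquad
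(w,w')=\textstyle\sum_i h_iw_i\overline{w'_i},
\]
where the $h_i$ are positive integers. From now on $\G=\SU(V)$. The group $\G(\R)$ acts on the
complex ball
\[
\D=\{z=(\tau,w,1):\ \im\tau>\sqrt d\,(w,w)\}\subset\mathbb P(\C^{n+1}).
\]
Let $j(g,z)$ be the last coordinate of the image of the vector $(\tau,w,1)$ under $g$, and put
$(f|g)(z)=j(g,z)^{-k}f(gz)$. A {\em Picard modular form} of weight $k$ is a holomorphic function on
$\D$ which is fixed by an arithmetic subgroup. It has a Fourier--Jacobi series
\begin{equation}\label{eq:FJ}
f(\tau,w)=\sum_{m\in N^{-1}\Z,\ m\geq0}\varphi_m(w)q^m,\qquad q=e^{2\pi i\tau}.
\end{equation}
The $\varphi_m$ are theta functions on an abelian variety $\C^{n-1}/\Lambda$, where $\Lambda$ is a
lattice in $K^{n-1}$. Its torsion points are represented by the vectors $a\in K^{n-1}$. Following
Shimura~\cite{Sh76}, we normalize the values at these points by setting
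\begin{equation}\label{eq:fa}
\varphi_m^*(a)=e^{-2\pi m\sqrt d\,(a,a)}\varphi_m(a),\qquad
f_a(\tau)=\sum_m\varphi_m^*(a)q^m .
\end{equation}
We say that $f$ has {\em bounded denominators at $a$} if $f_a$ has bounded denominators. A subset
of $K^{n-1}$ is {\em generic} if its image in $\C^{n-1}/\Lambda$ is Zariski dense. This does not
depend on $\Lambda$, and for $n=2$ it means that the image is infinite.

Our main result is the following.

\begin{thm}\label{thm:main}
Let $f$ be a Picard modular form. If $f$ has bounded denominators at a generic set of points, then
$f$ is a congruence form. Conversely, a congruence form has bounded denominators at every
$a\in K^{n-1}$.
\end{thm}

The bound on the denominators is allowed to depend on $a$. Since $\G(\Q)$ is transitive on cusps,
the theorem applies at any one cusp.

Mason's conjecture for vector-valued modular forms on $\SL_2$ was also proved in~\cite{CDT}, and it
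too extends to $\G$. Call a holomorphic function $f$ on $\D$ a {\em component form} if, for some
arithmetic group $\Gamma$, the functions $f|\gamma$, $\gamma\in\Gamma$, span a finite dimensional
space on which every transvection in $\Gamma$ acts with finite order. The image of $\Gamma$ may be
infinite. Such a function again has an expansion~\eqref{eq:FJ}.

\begin{thm}\label{thm:mason}
A component form which has bounded denominators at a generic set of points is a congruence form.
\end{thm}

A quantitative version of Theorem~A was recently obtained by Guo~\cite{Guo}. We know of no earlier
result of the type of Theorem~\ref{thm:main} or Theorem~\ref{thm:mason} for $n\geq2$.

\subsection*{A finiteness theorem}
Let $W\subset V$ be a $K$-subspace which contains a hyperbolic plane. Let $\G_W=\SU(W)\subset\G$,
acting trivially on $W^\perp$. The subspace $W$ defines a totally geodesic subvariety of
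$\Gamma\backslash\D$. When $\dim W=2$, we have $\G_W\simeq\SL_2$, and we call this subvariety a
{\em modular curve}. We say that $W$, or its subvariety, is {\em $\Gamma$-congruence} if
$\Gamma\cap\G_W(\Q)$ is a congruence subgroup of $\G_W(\Q)$.

\begin{thm}\label{thm:finite}
Let $\Gamma\subset\G(\Q)$ be an arithmetic group. The maximal $\Gamma$-congruence subspaces of $V$
form finitely many $\Gamma$-orbits.

In particular, if the $\Gamma$-congruence modular curves are Zariski dense in
$\Gamma\backslash\D$, then $\Gamma$ is a congruence subgroup. If $n=2$, infinitely many such curves
suffice.
\end{thm}

A non-arithmetic ball quotient has finitely many maximal totally geodesic subvarieties, by Bader,
Fisher, Miller, and Stover~\cite{BFMS} and Baldi and Ullmo~\cite{BU}. Theorem~\ref{thm:finite} is a
counterpart of this fact which separates congruence groups from the other arithmetic groups.

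\medskip

The series $f_a$ is the restriction of $f$ to a modular curve, so Theorem~A applies to it. The
difficulty is that we are given only a sparse family of curves, all through one cusp. We show that
a $p$-adic bound for $f_a$, whenever one exists, can be chosen independently of $a$. The $p$-adic
equidistribution of torsion points then carries this bound to every curve through the cusp; this is
Proposition~\ref{prop:all}. Any two cusps are joined by a dense family of modular curves, so a
second application reaches all modular curves. An argument with the congruence kernel finishes the
proof.

The equidistribution theorem we use is due to Chambert-Loir~\cite{CL}. The last step uses the
method of commuting lifts of local groups, see Prasad and Rapinchuk~\cite{PR16}. Congruence kernels
of subgroups were used in rank one by Raghunathan and Venkataramana~\cite{RV}. Specialization of
Fourier--Jacobi series at torsion points appears, for a different purpose, in~\cite{BR}.

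The cusps are essential to our method. It says nothing about cocompact lattices, or about the
compact totally geodesic curves in $\Gamma\backslash\D$.

\section{Preliminaries and notation}

We write $e(x)=e^{2\pi ix}$, and $\overline\Z$ is the ring of algebraic integers. A {\em $p$-adic
absolute value} on $\C$ is an absolute value which extends the $p$-adic one on $\Q$. The prime $p$
is arbitrary. The space of Picard modular forms of weight $k$ for $\Gamma$ is denoted by
$M_k(\Gamma)$.

\subsection{Modular curves through a cusp}\label{sec:curves}
Let $\ell_0=K(1,0,0)$. For $a\in K^{n-1}$ and $t\in\Q$, let $u(a,t)\in\G(\Q)$ be the unipotent
element which acts by
\[
(\tau,w)\mapsto(\tau+2\delta(w,a)+\delta(a,a)+t,\ w+a),
\]
and put $u(a)=u(a,0)$. The elements $u(0,t)$ are the transvections with center $\ell_0$. Any
arithmetic group contains $u(\lambda)$ for all $\lambda$ in some lattice $\Lambda\subset K^{n-1}$.
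The coefficients in~\eqref{eq:FJ} then satisfy
\begin{equation}\label{eq:theta}
\varphi(w+\lambda)=e\bigl(-m\delta(2(w,\lambda)+(\lambda,\lambda))\bigr)\varphi(w),
\qquad\lambda\in\Lambda .
\end{equation}

The hyperbolic planes which contain $\ell_0$ are the planes
\[
W_a=\ell_0+K(0,a,1)=u(a)W_0,\qquad a\in K^{n-1}.
\]
The group $\G_{W_0}=\SL_2$ acts in the usual way on the half plane $\{w=0\}$. By~\eqref{eq:fa},
\begin{equation}\label{eq:restrict}
f_a(\tau)=f(\tau+\delta(a,a),a)=(f|u(a))(\tau,0).
\end{equation}
Thus $f\mapsto f_a$ is a ring homomorphism. If $f\in M_k(\Gamma)$, then $f_a$ is a holomorphic
modular form of weight $k$ for the group $u(a)^{-1}\Gamma u(a)\cap\SL_2(\Q)$. This proves the
converse statement in Theorem~\ref{thm:main}.

The definition of a component form does not depend on the choice of $\Gamma$, and it is preserved
by $f\mapsto f|g$ for $g\in\G(\Q)$. Let $\mathcal V$ be the span of the $\Gamma$-translates of a
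component form. A basis of $\mathcal V$ has a Fourier series in $\tau$, whose vector of
coefficients $\Phi_m(w)$ satisfies~\eqref{eq:theta} up to the matrix of $u(\lambda)$ on
$\mathcal V$. This matrix has norm $e^{O(1+|\lambda|)}$, so
\[
\|\Phi_m(w)\|\leq e^{2\pi m\sqrt d\,(w,w)+O(1+|w|)}.
\]
For $m<0$, Liouville's theorem gives $\Phi_m=0$. Hence~\eqref{eq:FJ} holds for component forms.

\subsection{Forms in one variable}
We define component forms for $\SL_2$ in the same way, requiring also that all
$\SL_2(\Q)$-translates be holomorphic at $\infty$. If $f$ is a component form on $\D$, then each
$f_a$ is a component form for $\SL_2$.

It is proved in~\cite[\S7.3]{CDT} that Theorem~A holds for component forms. The statement there is
for $\mathrm{PSL}_2(\Z)$ and even weight. One reaches that case by multiplying by a power of
$\eta^2$ and replacing $\tau$ by a multiple. We need two standard variations.

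\begin{lemma}\label{lem:CDT}
Let $g$ be a component form for $\SL_2$. Then $g$ is a congruence form in each of the following
cases.
\begin{enumerate}
\item $g$ has bounded denominators.
\item $g$ is modular for an arithmetic group, and its coefficients are bounded for every $p$-adic
absolute value on $\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be $\Q$ or $\overline\Q$. Suppose that $g=\sum_{i=1}^rc_ig_i$, where the $c_i$ are linearly
independent over $F$ and the $g_i$ have coefficients in $F$. The vectors $(\sigma c_i)_i$, for
$\sigma\in\Aut(\C/F)$, span a subspace of $\C^r$ which is defined over $F$. It is therefore all of
$\C^r$. So each $g_i$ is a linear combination of the conjugate series $g^\sigma$.

In case~(1), we may take $F=\Q$ and $g_i\in\Z[[q^{1/N}]]$. Let $k$ be the weight. To say that $g$
is a component form is to say the following. The function $g/\eta^{2k}$, viewed as a Puiseux series
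in Legendre's parameter, solves a Fuchsian equation whose solutions are holomorphic off
$\{0,1,\infty\}$, and have finite monodromy and order at least $-k/6$ at these three points. These
conditions are algebraic, so they are preserved by $\Aut(\C)$. Hence the $g^\sigma$, and the $g_i$,
are component forms. By~\cite{CDT} the $g_i$ are congruence forms, and so is $g$.

In case~(2), the space of forms containing $g$ has a basis with coefficients in
$\mathcal O[1/M]$, where $\mathcal O$ is the ring of integers of a number field and $M$ is a
positive integer~\cite{ASD,Sc}. Take $F=\overline\Q$, with the $g_i$ in the $\overline\Q$-span of
this basis. Each $g^\sigma$ is bounded for all $p$-adic absolute values, and hence so is each
$g_i$. Only finitely many places occur in the denominators of $g_i$. So $g_i$ has bounded
denominators, and~(1) applies to it.
\end{proof}

\subsection{The congruence kernel}\label{sec:kernel}
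Let $\widehat G$ be the completion of $\G(\Q)$ with respect to its arithmetic subgroups. By strong
approximation there is an exact sequence
\[
1\to C\to\widehat G\xrightarrow{\ \pr\ }\G(\Af)\to1,
\]
where $\pr$ is open and $C$ is profinite, see~\cite[\S\S2--3]{PR08}. The closure $\widehat\Gamma$ of
an arithmetic group $\Gamma$ is compact and open, and $\widehat\Gamma\cap\G(\Q)=\Gamma$. The group
$\Gamma$ is a congruence subgroup if and only if $C\subset\widehat\Gamma$. The action of $\G(\Q)$
on Picard modular forms of weight $k$ extends to $\widehat G$, with open stabilizers.

We recall two further facts. First, the groups $\G(\Q)$ and $\G(\Q_p)$ have no proper noncentral
normal subgroups. Second, the metaplectic kernel is trivial, because $\G(\R)$ is not simply
connected~\cite{PRag}, \cite[Thm.~3]{PR08}. That is, a topological central extension of $\G(\Af)$
by $\R/\Z$ which splits over $\G(\Q)$ is trivial.

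For a hyperbolic plane $W$, let $\widehat G_W$ be the closure of $\G_W(\Q)$ in $\widehat G$, and
put $C_W=C\cap\widehat G_W$.

\begin{lemma}\label{lem:CW}
Let $\Gamma$ be an arithmetic group and let $f$ be a Picard modular form.
\begin{enumerate}
\item A hyperbolic plane $W$ is $\Gamma$-congruence if and only if $C_W\subset\widehat\Gamma$.
\item If $f_a$ is a congruence form, then $(f|c)_a=f_a$ for all $c\in C_{W_a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma(M)$ be the principal congruence subgroup of level $M$. The closure of
$\Gamma(M)\cap\G_W(\Q)$ is $\widehat{\Gamma(M)}\cap\widehat G_W$. These compact groups decrease to
$C_W$. Since $\widehat\Gamma$ is open, it contains $C_W$ if and only if it contains one of them.
This proves~(1).

For~(2), write $c$ as a limit of elements $u(a)h_iu(a)^{-1}$ with $h_i\in\SL_2(\Q)$. Then $h_i\to1$
in the congruence topology. For large $i$ we have $f|c=f|u(a)h_iu(a)^{-1}$, and
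so~\eqref{eq:restrict} gives $(f|c)_a=f_a|h_i=f_a$.
\end{proof}

\section{From a generic set of modular curves to all of them}

The following proposition is the arithmetic core of the paper. It is proved in
\S\ref{sec:proof-prop}. In this section we deduce the theorems of the introduction from it.

\begin{propos}\label{prop:all}
Let $f$ be a Picard modular form with bounded denominators at a generic set of points. Then $f_a$
is a congruence form for every $a\in K^{n-1}$.
\end{propos}

\begin{lemma}\label{lem:one-cusp}
Let $\Gamma$ be an arithmetic group. If $W_a$ is $\Gamma$-congruence for a generic set of $a$, then
$W_a$ is $\Gamma$-congruence for every $a$.
\end{lemma}

\begin{proof}
Let $\Gamma_1$ be a torsion free congruence subgroup; it acts freely on $\D$. Replacing $\Gamma$ by
$\Gamma\cap\Gamma_1$, we may assume $\Gamma\subset\Gamma_1$. Choose $k$ so that $M_k(\Gamma)$ embeds
$\Gamma\backslash\D$ in projective space~\cite{BB}. Every $f\in M_k(\Gamma)$ satisfies the
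hypothesis of Proposition~\ref{prop:all}. Hence $f_a$ is a congruence form for all such $f$ and all
$a$.

Fix $a$ and $c\in C_{W_a}$. Since $C\subset\widehat\Gamma_1$, we have $c\in\widehat\Gamma\gamma$
for some $\gamma\in\Gamma_1$. By Lemma~\ref{lem:CW}(2), $(f|\gamma)_a=f_a$ for all
$f\in M_k(\Gamma)$. So if $z\in\D$ has $w$-coordinate $a$, then $z$ and $\gamma z$ have the same
image in projective space. Thus $\gamma z\in\Gamma z$, which forces $\gamma\in\Gamma$ and
$c\in\widehat\Gamma$. Now apply Lemma~\ref{lem:CW}(1).
\end{proof}

\begin{lemma}\label{lem:generate}
The groups $C_W$, where $W$ runs over all hyperbolic planes, generate a dense subgroup of $C$.
\end{lemma}

\begin{proof}
Let $C'$ be the closed subgroup which they generate. It is normalized by $\G(\Q)$, so it is normal
in $\widehat G$.

For an isotropic line $\ell\subset V$, let $\mathbf Z_\ell\simeq\mathbb G_a$ be the group of
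transvections with center $\ell$. Its arithmetic subgroups are congruence subgroups. So $\pr$ maps
the closure of $\mathbf Z_\ell(\Q)$ in $\widehat G$ isomorphically onto $\mathbf Z_\ell(\Af)$. Let
$Z_{\ell,p}$ be the subgroup corresponding to $\mathbf Z_\ell(\Q_p)$. Let $J_p$ be the closed
subgroup generated by the $Z_{\ell,p}$ for all $\ell$. It is normal in $\widehat G$, and
consequently $\pr(J_p)=\G(\Q_p)$.

We claim that $C\subset J_p$. Let $\Omega\subset\widehat G$ be a compact open subgroup, and put
$S=\{\infty,p\}$. The group $\Omega J_p$ is open, and it has finite index in
\[
\Omega J_pC=\pr^{-1}\bigl(\pr(\Omega)\G(\Q_p)\bigr).
\]
Hence $\Omega J_p\cap\G(\Q)$ is an $S$-arithmetic group. By Theorem~B it contains
$\pr^{-1}(U)\cap\G(\Q)$ for some open subgroup $U\subset\G(\Af)$. Taking closures, we get
$C\subset\pr^{-1}(U)\subset\Omega J_p$. The claim follows, since $\Omega$ is arbitrary and $J_p$ is
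closed.

Let $p\neq p'$. Any two isotropic lines $\ell,\ell'$ lie in a hyperbolic plane $W$. The groups
$Z_{\ell,p}$ and $Z_{\ell',p'}$ lie in $\widehat G_W$, and their images in $\G(\Af)$ commute. So
their commutators lie in $C_W$. It follows that $J_p$ and $J_{p'}$ commute modulo $C'$. As
$C\subset J_{p'}$, every $J_p$ centralizes $C/C'$. The $J_p$ together generate a dense subgroup of
$\widehat G$. Therefore $C/C'$ is central in $\widehat G/C'$.

A continuous character $\chi$ of $C/C'$ now defines a central extension of $\G(\Af)$ by $\R/\Z$
which splits over $\G(\Q)$. This extension is trivial by \S\ref{sec:kernel}, so $\chi$ extends to a
continuous character of $\widehat G$. The dense subgroup $\G(\Q)$ is perfect, so $\chi$ is trivial.
Hence $C'=C$.
\end{proof}

\begin{propos}\label{prop:group}
Let $\Gamma$ be an arithmetic group. If $W_a$ is $\Gamma$-congruence for a generic set of $a$, then
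$\Gamma$ is a congruence subgroup.
\end{propos}

\begin{proof}
By Lemma~\ref{lem:one-cusp}, every hyperbolic plane which contains a line of $\Gamma\ell_0$ is
$\Gamma$-congruence. Let $g\in\G(\Q)$ and $\Gamma'=g^{-1}\Gamma g$. Then every hyperbolic plane
which contains a line of $g^{-1}\Gamma\ell_0$ is $\Gamma'$-congruence.

These lines are dense in $\partial\D$, because $\Gamma$ is a lattice. Each of them other than
$\ell_0$ has the form $K(\tau,a,1)$, and then it lies in $W_a$. Hence $W_a$ is $\Gamma'$-congruence
for a set of $a$ which is dense in $\C^{n-1}$, and is therefore generic.

Apply Lemma~\ref{lem:one-cusp} to $\Gamma'$. It shows that every hyperbolic plane containing
$g\ell_0$ is $\Gamma$-congruence. By Witt's theorem, $g\ell_0$ is an arbitrary isotropic line.
Lemmas~\ref{lem:CW}(1) and~\ref{lem:generate} now give $C\subset\widehat\Gamma$.
\end{proof}

The next lemma is needed only for Theorem~\ref{thm:mason}.

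\begin{lemma}\label{lem:nondeg}
Let $\mathcal V$ be the span of the $\Gamma$-translates of a component form. The set of $a$ for
which $f\mapsto f_a$ is not injective on $\mathcal V$ is not generic.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the manifold of complex projective lines which meet $\D$. It is connected and
homogeneous under $\G(\R)$. For $L\in\mathcal G$, let $\Psi(L)\subset\mathcal V$ be the subspace of
functions which vanish on $L\cap\D$. Locally, $\Psi(L)$ is cut out by linear forms which depend
holomorphically on $L$, namely the Taylor coefficients along $L$. So $\dim\Psi(L)$ is minimal
exactly on the complement $\mathcal G^\circ$ of a proper analytic subset. On $\mathcal G^\circ$,
the map $\Psi$ is a $\Gamma$-equivariant holomorphic map to a Grassmannian.

Lines through the points of $\Gamma\ell_0$ are dense in $\mathcal G$. Thus $\mathcal G^\circ$
contains a line $\{w=w_0\}$. The nearby lines are $\{w=\alpha\tau+\beta\}$, with $(\alpha,\beta)$
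close to $(0,w_0)$, and $u(0,t)$ acts by $(\alpha,\beta)\mapsto(\alpha,\beta-t\alpha)$.

Choose $N>0$ so that $u(0,N)$ acts trivially on $\mathcal V$, and let $R$ be a local coordinate
function of $\Psi$. For any $\alpha$, and any $\beta$ near $w_0$, expand
\[
R(\varepsilon\alpha,\beta+s\alpha)=\sum_ir_i(s)\varepsilon^i .
\]
This function is invariant under $s\mapsto s-N\varepsilon$. If $r_i$ were the first nonconstant
coefficient, this substitution would change it by
$-Nr_i'(s)\varepsilon^{i+1}+O(\varepsilon^{i+2})$. So all the $r_i$ are constant. Hence the vector
field generating $u(0,t)$ annihilates $\Psi$ on an open set, and so on all of $\mathcal G^\circ$.

The elements of ${\rm Lie}\,\G(\R)$ which annihilate $\Psi$ thus form a nonzero
${\rm Ad}(\Gamma)$-invariant subspace. By the Borel density theorem it is the whole Lie algebra. So
$\Psi$ is constant on $\mathcal G^\circ$. Its value consists of functions which vanish on a dense
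set of lines, and is therefore $0$.

Consequently, the set of $w_1$ with $\Psi(\{w=w_1\})\neq0$ is a proper analytic subset of
$\C^{n-1}$. It is invariant under a lattice $\Lambda\subset K^{n-1}$, and Chow's theorem gives the
lemma.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:CDT}(1), $f_a$ is a congruence form for all $a$ in a generic set $\Sigma$. The
orbit of $f$ under the compact group $C$ is finite. Each nonzero difference $f|c-f$ has a nonzero
Fourier--Jacobi coefficient, and the zero set of a nonzero theta function is not generic. Remove
these finitely many zero sets from $\Sigma$. The remaining set is generic, and for $a$ in it,
$(f|c)_a=f_a$ implies $f|c=f$.

By Lemma~\ref{lem:CW}(2), the group $C_{W_a}$ fixes $f$ for these $a$. Let $\Gamma_f$ be the
stabilizer of $f$ in $\G(\Z)$. By Lemma~\ref{lem:CW}(1), these planes $W_a$ are
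$\Gamma_f$-congruence. So $\Gamma_f$ is a congruence subgroup by Proposition~\ref{prop:group}. The
converse was proved in \S\ref{sec:curves}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mason}]
Let $f\neq0$ be the form. Take $\Gamma=\G(\Z)$, let $\mathcal V$ be the span of the
$\Gamma$-translates of $f$, and let $\Gamma_f$ be the stabilizer of $f$ in $\Gamma$.

By Lemmas~\ref{lem:CDT}(1) and~\ref{lem:nondeg}, there is a generic set of $a$ for which $f_a$ is a
congruence form and restriction to $\{w=a\}$ is injective on $\mathcal V$. For such $a$, we have
$(f|\gamma-f)_a=0$ for all $\gamma$ in a congruence subgroup of $\Gamma\cap\G_{W_a}(\Q)$. Hence
$\Gamma_f$ contains this subgroup.

Choose a basis of $\mathcal V$ which contains $f$. The matrix entries of $\Gamma$ generate a
finitely generated subring of $\C$. Its maximal ideals $I$ have finite index, and their
intersection is zero. Let $\Gamma_I$ be the stabilizer of $f$ modulo $I$. Then $\Gamma_I$ has
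finite index in $\Gamma$, and $\Gamma_f=\bigcap_I\Gamma_I$. By Proposition~\ref{prop:group}, every
$\Gamma_I$ is a congruence subgroup. So $\Gamma_f$ is closed in the congruence topology.

Finally, $\Gamma_f$ contains the kernel of the action of $\Gamma$ on $\mathcal V$. This is an
infinite normal subgroup, so it is Zariski dense. A Zariski dense subgroup of $\G(\Z)$ has open
closure in $\G(\Af)$, by strong approximation~\cite{We}. Hence $\Gamma_f$ is a congruence subgroup.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The group $\Gamma$ has finitely many orbits on isotropic lines. After conjugating $\Gamma$, it
therefore suffices to consider subspaces containing $\ell_0$. Those which contain a hyperbolic
plane are the spaces $W_P=\sum_{a\in P}W_a$, where $P$ is an affine $K$-subspace of $K^{n-1}$.

Let $\Sigma$ be the set of $a$ for which $W_a$ is $\Gamma$-congruence. It is invariant under a
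lattice $\Lambda$ with $u(\Lambda)\subset\Gamma$. By Raynaud's theorem~\cite{Ray}, the Zariski
closure of its image in $\C^{n-1}/\Lambda$ is a finite union of torsion translates of abelian
subvarieties. A complex subspace spanned by vectors of $\Lambda$ is defined over $K$. So the
irreducible components of the closure are the images of the complexifications of affine
$K$-subspaces $P_1,\dots,P_r$, and $\Sigma\cap P_i$ is generic in $P_i$.

Each $W_{P_i}$ is $\Gamma$-congruence. This is clear if $P_i$ is a point. Otherwise it follows from
Proposition~\ref{prop:group}, applied to $W_{P_i}$ in place of $V$.

Conversely, suppose that $W_P$ is $\Gamma$-congruence. Then $P\subset\Sigma$. By irreducibility,
$P\subset P_i+\lambda$ for some $i$ and some $\lambda\in\Lambda$. Thus
$W_P\subset u(\lambda)W_{P_i}$, with equality if $W_P$ is maximal. This proves the first statement.

If $\Gamma$ is not a congruence subgroup, then the maximal $\Gamma$-congruence subspaces are
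proper. They define finitely many proper algebraic subvarieties of $\Gamma\backslash\D$, and these
contain all the $\Gamma$-congruence modular curves. The remaining statements follow.
\end{proof}

\section{Theta functions and uniform bounds}

In this section we show that every Picard modular form is integral over a ring of forms whose
denominators are bounded uniformly in $a$.

\subsection{Values at torsion points}\label{sec:values}
Let $m>0$ be rational, and put $H(w,w')=4m\sqrt d\,(w,w')$. We are free to shrink $\Lambda$, so we
assume that $\Lambda=M\mathcal O_K^{n-1}$ and $\im H(\Lambda,\Lambda)\subset2\Z$. Let $\Theta_m$ be
the space of entire solutions of~\eqref{eq:theta}. It is the space of sections of a symmetric ample
line bundle $L$ on $A=\C^{n-1}/\Lambda$. The total space of $L$ is the quotient of
$\C^{n-1}\times\C$ by
\[
(w,\zeta)\mapsto\bigl(w+\lambda,\ e^{\pi H(w,\lambda)+\pi H(\lambda,\lambda)/2}\zeta\bigr).
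\]
For $a\in K^{n-1}$, let $\epsilon_a$ be the class of $(a,e^{\pi H(a,a)/2})$ in the fiber of $L$
over $a$. The normalized value $\theta^*(a)$ of~\eqref{eq:fa} is the value of the section $\theta$
at $a$, divided by $\epsilon_a$.

The variety $A$ is a power of an elliptic curve with complex multiplication. So there is a number
field $F_0$ over which $A$ and the symmetric bundle $L$ are defined, and over which $A$ has good
reduction everywhere~\cite{ST}. We choose the model of $L$ so that $\epsilon_0$ is rational. Let
$\mathcal A$ be the abelian scheme over $\mathcal O_{F_0}$ extending $A$. Let $\mathcal L$ be the
extension of $L$ which is trivialized by $\epsilon_0$ along the zero section. The following fact is
well known; compare~\cite{Sh76,Mu}.

\begin{lemma}\label{lem:values}
For every $a\in K^{n-1}$, the vector $\epsilon_a$ is algebraic, and it generates the fiber of
$\mathcal L$ at the point of $\mathcal A(\overline\Z)$ defined by $a$. Consequently:
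\begin{enumerate}
\item For $\theta\in\Theta_m$, the values $\theta^*(a)$, $a\in K^{n-1}$, all lie in one finitely
generated $\overline\Z$-submodule of $\C$.
\item Up to a unit of $\overline\Z$, the value $\theta^*(a)$ depends only on the image of $a$ in
$A$.
\item If $\sigma\in\Aut(\C/F_0)$ fixes $\theta$, then $\sigma(\theta^*(a))$ equals
$\theta^*(\sigma a)$ up to a unit of $\overline\Z$. Here $\sigma$ acts on the torsion points of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a positive integer $b$ with $ba\in\Lambda$. By the theorem of the cube, there is a unique
isomorphism $\mathcal L^{b^2}\simeq[b]^*\mathcal L$ which respects the trivializations along the
zero section. Over $\C$ it is given by $(w,\zeta)\mapsto(bw,\zeta)$. It therefore takes
$\epsilon_a^{\otimes b^2}$ to $\epsilon_{ba}=\epsilon_0$. So $\epsilon_a^{\otimes b^2}$ is an
algebraic generator, and hence so is $\epsilon_a$.

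It follows that sections of $\mathcal L$ have normalized values in $\overline\Z$. These sections
span $\Theta_m$, which proves~(1). Parts~(2) and~(3) hold because two generators of a fiber differ
by a unit.
\end{proof}

\subsection{Theta constants}\label{sec:constants}
For $z=(\tau,w,1)\in\D$, define a complex quadratic form on $K\times\Q^{n-1}\simeq\Q^{n+1}$ by
\[
Q_z(x,y)=|x|^2\tau+\delta\sum_ih_i\bigl(2y_i^2-4y_ixw_i+x^2w_i^2\bigr).
\]
Its imaginary part is
\[
|x|^2\bigl(\im\tau-\sqrt d\,(w,w)\bigr)+2\sqrt d\sum_ih_i\bigl(y_i-{\rm Re}(xw_i)\bigr)^2,
\]
which is positive definite. So $2Q_z$ is a point $\Omega(z)$ of the Siegel upper half space. We now
check that $z\mapsto\Omega(z)$ is the usual equivariant embedding.

Equip $V$ with the alternating form $E={\rm Tr}_{K/\Q}\langle\,,\rangle$. Consider the period map
\[
\Pi_z(v)=(v_1-\tau v_3,\ v_2-v_3w,\ \langle z,v\rangle)\in\C^{n+1},
\]
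extended $\C$-linearly to $V\otimes_\Q\C$. Its kernel is Lagrangian. The subspaces
\[
V'=\{(\alpha,\delta\nu,0):\alpha\in K,\ \nu\in\Q^{n-1}\},\qquad
V''=\{(0,y,x):x\in K,\ y\in\Q^{n-1}\}
\]
are complementary Lagrangians. On $V'\otimes\C$ we use coordinates $(\alpha,\beta,\nu)$, where
$\beta$ extends $\bar\alpha$. There
$\Pi_z=(\alpha,\ \delta\nu,\ -\beta+2\delta^2\sum h_iw_i\nu_i)$, which is an isomorphism whose
determinant does not depend on $z$.

For $v=(0,y,x)\in V''$, the vector $v'\in V'\otimes\C$ with $\Pi_z(v')=\Pi_z(v)$ is given by
\[
\alpha=-\tau x,\qquad\delta\nu=y-xw,\qquad
\beta=-\tau\bar x+2\delta\sum_ih_iw_i(2y_i-xw_i).
\]
Hence $E(v',v)=\alpha\bar x+\beta x-4\delta^2\sum h_i\nu_iy_i=-2Q_z(x,y)$. So $\Omega(z)$ is the
period matrix of $\Pi_z$.

Let $g\in\G(\R)$. The first $n$ coordinates of $\Pi_z$ identify $\C^{n+1}/\C z$ with $\C^n$, and in
these coordinates $g$ has determinant $j(g,z)^{-1}$. The last coordinate is also multiplied by
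$j(g,z)^{-1}$. Thus $\Pi_{gz}\circ g=A_g\Pi_z$ with $\det A_g=j(g,z)^{-2}$. It follows that
$\Omega$ is equivariant for the inclusion $\G\subset{\rm Sp}(V,E)$, and that Siegel modular forms
of weight $1$ pull back to Picard modular forms of weight $2$.

Now let $X\subset K$ and $Y\subset\Q^{n-1}$ be cosets of lattices, and put
\begin{gather*}
\theta_{X,Y}(z)=\sum_{x\in X,\ y\in Y}e(Q_z(x,y))=\sum_{x\in X}\vartheta_Y(xw)\,q^{|x|^2},\\
\vartheta_Y(w)=\sum_{y\in Y}e\Bigl(\delta\sum_ih_i(2y_i^2-4y_iw_i+w_i^2)\Bigr).
\end{gather*}
By the transformation formula for theta constants~\cite{Ig,Mu}, the products of two such series, as
functions of $\Omega$, span a space of Siegel modular forms of weight $1$ which is stable under the
rational symplectic group. So the products $\theta_{X,Y}\theta_{X',Y'}$ span a $\G(\Q)$-stable
space $\mathcal T$ of Picard modular forms of weight $2$.

\begin{lemma}\label{lem:integral}
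Let $f$ be a Picard modular form. There are a finite set $\Xi\subset\C$, holomorphic functions
$P_1,\dots,P_r$ on $\D$ which are polynomials in elements of $\mathcal T$, and a relation
\[
f^r+P_1f^{r-1}+\dots+P_r=0,
\]
such that for every $i$ and every $a\in K^{n-1}$, all coefficients of $(P_i)_a$ lie in the
$\overline\Z$-module generated by $\Xi$.
\end{lemma}

\begin{proof}
Let $\mu\in\Z^{n-1}$ be sufficiently divisible. The substitution $y\mapsto y+\mu$ shows that
$\vartheta_Y$ satisfies~\eqref{eq:theta} with $m=1$ and $\lambda=\mu$. It also
satisfies~\eqref{eq:theta} with $\lambda=\delta\mu$, because $e(4d\sum h_iy_i\mu_i)=1$ for
$y\in Y$. So $\vartheta_Y\in\Theta_1$ for a suitable $\Lambda$. Moreover,
\[
(\theta_{X,Y})_a=\sum_{x\in X}\vartheta_Y^*(xa)\,q^{|x|^2}.
\]
By Lemma~\ref{lem:values}(1), the coefficients of all these series lie in one finitely generated
$\overline\Z$-module. This property passes to polynomials in the $\theta_{X,Y}$ with complex
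coefficients. It remains to show that $f$ is integral over $\C[\mathcal T]$.

Let $T=\theta_{X,Y}^2$ with $X=\mathcal O_K$ and $Y=\Z^{n-1}$. Its constant term is
$\vartheta_Y(0)^2>0$. The group $\G(\Q)$ is transitive on cusps and dense in $\G(\R)$. So the forms
$T|g\in\mathcal T$, for $g\in\G(\Q)$, have no common zero on $\D$ or at the cusps.

Let $\Gamma$ be a neat arithmetic group which fixes $f$. Each $T|g$ has a finite $\Gamma$-orbit,
and the common zeros of this orbit form a closed subset of the Baily--Borel compactification of
$\Gamma\backslash\D$. By compactness, finitely many forms $T_0,\dots,T_s\in\mathcal T$ have no
common zero. Shrink $\Gamma$ so that it fixes each of them.

The automorphic line bundle is ample on the compactification~\cite{BB}. So the $T_i$ define a
finite morphism from it to $\mathbb P^s$, and $\bigoplus_tM_{2t}(\Gamma)$ is a finite module over
$\C[T_0,\dots,T_s]$. Hence $f^2$, and with it $f$, is integral over this ring.
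\end{proof}

\section{The main lemma}

We keep the notation of \S\ref{sec:values}. The following lemma is where genericity is used.

\begin{lemma}[Main Lemma]\label{lem:main}
Let $\theta\in\Theta_m$, and let $\Sigma\subset K^{n-1}$ be generic. Let $|\cdot|$ be a $p$-adic
absolute value on $\C$, and let $F\subset\C$ be a finitely generated field. Suppose that
\[
|\sigma(\theta^*(b))|\leq B\qquad\text{for all $b\in\Sigma$ and all $\sigma\in\Aut(\C/F)$.}
\]
Then $|\theta^*(a)|\leq B$ for all $a\in K^{n-1}$.
\end{lemma}

We use the following case of Chambert-Loir's equidistribution theorem
\cite[Thm.~3.1 and the examples after it]{CL}.

\begin{thm}\label{thm:equi}
Let $A$ be an abelian variety over a number field, with good reduction at a finite place $v$. Let
$(b_i)$ be a sequence of torsion points such that each proper subvariety contains only finitely
many terms. Then the probability measures on the Galois orbits of the $b_i$ converge weakly, on the
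Berkovich space of $A$ at $v$, to the Dirac mass at the point $\xi$ which reduces to the generic
point of the special fiber.
\end{thm}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Enlarge $F$ so that it contains $F_0$ and so that $\theta$ is defined over $F$. The field
$F_1=F\cap\overline\Q$ is a number field, and every element of $\Gal(\overline\Q/F_1)$ extends to
an element of $\Aut(\C/F)$. Let $\Sigma'\subset K^{n-1}$ be the preimage of the union of the
$\Gal(\overline\Q/F_1)$-orbits of the points of $\Sigma$ in $A$. By parts~(2) and~(3) of
Lemma~\ref{lem:values},
\begin{equation}\label{eq:onSigma}
|\theta^*(b)|\leq B\qquad\text{for all $b\in\Sigma'$.}
\end{equation}

We first show that for every $\vartheta\in\Theta_m$ which is defined over $\overline\Q$,
\begin{equation}\label{eq:sup}
|\vartheta^*(a)|\leq\sup_{b\in\Sigma'}|\vartheta^*(b)|\qquad\text{for all $a\in K^{n-1}$.}
\end{equation}
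Assume $\vartheta\neq0$, and work over a finite extension of $F_1$ over which $\vartheta$ is
defined. Let $v$ be the place given by $|\cdot|$. The model $\mathcal L$ defines a continuous
function $\|\vartheta\|$ on the Berkovich space of $A$ at $v$. By Lemma~\ref{lem:values}, its value
at the torsion point $a$ is $|\vartheta^*(a)|$.

The function $\|\vartheta\|$ attains its maximum at $\xi$. Indeed, the special fiber is integral,
so a multiple of $\vartheta$ is a section of $\mathcal L$ at $v$ which does not vanish at the
generic point of that fiber. This multiple has norm at most $1$ everywhere, and norm $1$ at $\xi$.

The image of $\Sigma$ in $A$ is Zariski dense, and $A$ has only countably many subvarieties over
$\overline\Q$. So this image contains a sequence as in Theorem~\ref{thm:equi}. By that theorem,
$\|\vartheta\|(\xi)$ is a limit of averages of $|\vartheta^*|$ over finite subsets of $\Sigma'$.
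This proves~\eqref{eq:sup}.

We now pass to $\theta$, which need not be algebraic. Let $\vartheta_1,\dots,\vartheta_s$ be a
basis of $\Theta_m$ consisting of sections of $\mathcal L$. The determinants
$\det(\vartheta_i^*(b_j))$, for $b_1,\dots,b_s\in\Sigma'$, are algebraic integers. They are not all
zero, since $\Sigma'$ is generic. Given $\varepsilon>0$, choose the $b_j$ so that the absolute
value of the determinant is within a factor $1+\varepsilon$ of its supremum.

Let $\psi_1,\dots,\psi_s$ be the basis of $\Theta_m$ which is dual to the functionals
$\vartheta\mapsto\vartheta^*(b_j)$. It is defined over $\overline\Q$. By Cramer's rule,
$|\psi_j^*|\leq1+\varepsilon$ on $\Sigma'$. By~\eqref{eq:sup}, the same bound holds on all of
$K^{n-1}$. Since $\theta=\sum_j\theta^*(b_j)\psi_j$, the ultrametric inequality
and~\eqref{eq:onSigma} give $|\theta^*(a)|\leq(1+\varepsilon)B$. Let $\varepsilon\to0$.
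\end{proof}

\section{Proof of Proposition~\ref{prop:all}}\label{sec:proof-prop}

Let $f$ have bounded denominators at every point of the generic set $\Sigma$. Let $P_1,\dots,P_r$
and $\Xi$ be as in Lemma~\ref{lem:integral}, and put $F=\Q(\Xi)$. Fix a $p$-adic absolute value
$|\cdot|$ on $\C$, and put
\[
B=\max\bigl(1,\ \max_{\zeta\in\Xi}|\zeta|\bigr).
\]

Let $\sigma\in\Aut(\C/F)$. For a series $g=\sum c_mq^m$, write $\|g\|_\sigma=\sup_m|\sigma(c_m)|$.
This norm is multiplicative on the series for which it is finite, since it is the limit as
$\rho\to1^-$ of the Gauss norms of radius $\rho$. The automorphism $\sigma$ fixes $\Xi$ and
preserves $\overline\Z$. Therefore $\|(P_i)_a\|_\sigma\leq B$ for all $i$ and all $a$.

Let $b\in\Sigma$. The coefficients of $f_b$ lie in a finitely generated group, so
$\|f_b\|_\sigma<\infty$. Restricting the relation of Lemma~\ref{lem:integral} to $\{w=b\}$, we get
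\[
\|f_b\|_\sigma^{\,r}\leq B\max_{1\leq i\leq r}\|f_b\|_\sigma^{\,r-i}.
\]
Hence $\|f_b\|_\sigma\leq B$. In other words,
\[
|\sigma(\varphi_m^*(b))|\leq B\qquad
\text{for all $m$, all $b\in\Sigma$, and all $\sigma\in\Aut(\C/F)$.}
\]

Apply Lemma~\ref{lem:main} to each $\varphi_m$ with $m>0$. Since $\varphi_0$ is constant, we
conclude that $|\varphi_m^*(a)|\leq B$ for all $m\geq0$ and all $a\in K^{n-1}$. The constant $B$
does not depend on $m$. So for every $a$, the coefficients of the modular form $f_a$ are bounded
for every $p$-adic absolute value on $\C$. By Lemma~\ref{lem:CDT}(2), $f_a$ is a congruence form.
\qed

\end{document}
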